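\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[The time needed for localization]{The time needed for localization on the intersection of a simplex and a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee showed that a uniform point on the intersection of a simplex and a large sphere in $\rr^n$ has a single giant coordinate. We prove that this localization is produced dynamically by the standard stochastic model of the discrete nonlinear Schr\"odinger chain. It takes time at most $n^{18/7+o(1)}$ from any initial law with exponentially bounded density, and time exactly $n^{5/2+o(1)}$ from a state with two equal peaks. This disproves the $n^3$ law predicted in the physics literature.
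\end{abstract}
\maketitle

\section{Introduction}
Fix a real number $b>2$, and for large $n$ let
\[
{\textstyle K:=\{x\in(0,\infty)^n:\ \sum_1^n x_i=n,\ \sum_1^n x_i^2=bn\}.}
\]
We regard the indices as the sites of a ring, $x_i$ as the mass at site $i$, and $x_i^2$ as its energy. Let $M_1$ and $M_2$ be the two largest coordinates. Call a sequence of random points $X\in K$ \emph{localized} if
\[
\frac{M_1^2}{n}\to b-2,\qquad \frac{M_2^2}{n}\to0,\qquad \frac1n\sum_{i=1}^n\delta_{X_i}\to Exp(1)
\]
in probability. Chatterjee \cite{cha} proved that a point drawn from the uniform distribution $\mu$ on $K$ is localized. The giant coordinate is known as a \emph{breather}. We ask how long a system with local interactions takes to reach this state.

The dynamics is the microcanonical Monte Carlo model of \cite{iflop,ipp}. Three numbers with given sum and sum of squares lie on a circle, whose positive part is either the whole circle or three arcs. An \emph{update} at $i$ replaces $(x_i,x_{i+1},x_{i+2})$ by a uniform point of the component that contains it. Updates occur at rate one at each site. The resulting process $X(t)$ is reversible with respect to $\mu$.

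\begin{thm}\label{thm1}
Fix $A,\ep>0$. If $X(0)$ has density at most $e^{An}$ with respect to $\mu$ and $t_n\ge n^{18/7+\ep}$, then $X(t_n)$ is localized.
\end{thm}

For example, $X(0)$ may be uniform among the points of $K$ whose coordinates are all below a constant larger than $b$. The next theorem gives the exact exponent for the last stage, in which two breathers compete.

\begin{thm}\label{thm2}
Let $\ell=\sqrt{(b-2)n/2}$. Let $X(0)$ follow $\mu$ conditioned on the coordinates at sites $0$ and $\lfloor n/2\rfloor$ lying in $[\ell,\ell+1]$. For any $\ep>0$:
\begin{enumerate}
\item[$(a)$] With probability tending to one, both coordinates stay within $n^{1/4}$ of $\ell$ until time $n^{5/2-\ep}$.
\item[$(b)$] If $t_n\ge n^{5/2+\ep}$, then $X(t_n)$ is localized.
\end{enumerate}
\end{thm}

Both upper bounds are cases of the following result.

\begin{thm}\label{thm3}
Fix $A,\ep>0$ and let $\sqrt n\le Q\le An$. If $X(0)$ has density at most $e^Q$ with respect to $\mu$ and $t_n\ge n^{2+\ep}\min\{Q,n^{4/7}\}$, then $X(t_n)$ is localized.
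\end{thm}

The problem comes from the discrete nonlinear Schr\"odinger equation, whose surface of constant mass and energy reduces to $K$ when the hopping energy is neglected. Rasmussen et al.\ \cite{rckg} and Rumpf \cite{rumpf} argued from entropy that the excess energy should gather in breathers, and Johansson and Rasmussen \cite{jr} asked for the time scales involved. Iubini, Politi and Politi \cite{ipp,ipp2} studied this question for the process $X(t)$. They concluded, from simulations and a scaling argument, that the distance between breathers grows like $t^{1/3}$, and that two breathers on a ring of length $n$ coexist for a time of order $n^3$ \cite[Section 5]{ipp}. Since $18/7=2.571\ldots$, Theorems \ref{thm1} and \ref{thm2} show that this law fails for large $n$.

There is a heuristic reason. The argument of \cite{ipp} treats the energy of a breather as an unbiased random walk with diffusivity $1/n$. But a breather of energy $E$ takes mass $\sqrt E$ from the other sites, which costs entropy $\sqrt E$. Two equal breathers sit at a maximum of this cost, with curvature $n^{-3/2}$, and so they separate at rate $n^{-5/2}$. This suggests the coarsening exponent $2/5$. The same mechanism has been discussed heuristically for models with one conservation law \cite{rs,gd}, and the early simulations in the preprint version of \cite{iflop} gave the exponent $0.37$.

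Rigorous work on the formation of condensates includes \cite{bjl,abcj}, on zero-range processes with a fixed number of sites. We know of no earlier rigorous result on the localization time of $X(t)$. Our theorems place the worst case exponent between $5/2$ and $18/7$, and we have not closed this gap. They make no claim about the deterministic equation or about the infinite line.

The proof follows the supremum of the density of $X(t)$ as it decreases. This uses the truncation argument behind the spectral profile \cite{gmt}, but one level at a time, so that we can exploit the fact that few levels are slow. Proposition \ref{main} shows that a slow level must be close to the cost of $k$ equal breathers for some integer $k$. Its proof borrows comparison along paths from \cite{dsc}, the use of the Dirichlet form to equilibrate distant sites from \cite{gpv}, and the decomposition of entropy by coordinates from \cite{ly}.

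\section{Preliminaries}
Let $P_i$ be the Markov kernel of the update at $i$. It is an orthogonal projection in $L^2(\mu)$. The Dirichlet form is
\[
\cE(g)=\sum_i\cE_i(g),\qquad \cE_i(g):=\|g-P_ig\|^2 .
\]
Fix a sufficiently small $\alpha>0$, and put
\[
H:=n^\alpha,\qquad \delta:=H^{-4},\qquad \eta:=H^{-9},\qquad R:=\lceil 48/\alpha\rceil .
\]
The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $b$, $A$ and $\alpha$. The exponent in $H^{O(1)}$ is always an absolute constant. Throughout, $n$ is large.

Let $\sigma$ be the measure on $K$ obtained by disintegrating Lebesgue measure over the two sums, and let $Z:=\sigma(K)$. Then $\mu=\sigma/Z$. If two coordinates $u,v$ are eliminated and their order is fixed, $\sigma$ has density $1/(2|u-v|)$ in the others. If three are eliminated, their circle carries the measure $d\theta/(2\sqrt3)$, where $\theta$ is the angle.

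Let $Y_1,Y_2,\ldots$ be i.i.d.\ $Exp(1)$. For $k=1,2$, let $\ell_k:=\sqrt{(b-2)n/k}$, and let $K_k\subset K$ be the set where $k$ specified coordinates lie in $[\ell_k,\ell_k+1]$.

\begin{lmm}\label{vol}
We have $\sigma(K_k)\gtrsim n^{-1}e^{n-k\ell_k}$. The set where $n-3$ specified coordinates form a point of $B\subset\rr^{n-3}$ and have sum at most $s$ has $\sigma$-measure at most $2e^s\,\pp((Y_1,\ldots,Y_{n-3})\in B)$.
\end{lmm}
\begin{proof}
Let $p$ be the density of $\sum_1^{n-k}(Y_i,Y_i^2)$. Then $e^{-n}\sigma(K_k)$ is the integral of $e^{-\sum u_i}p(n-\sum u_i,\,bn-\sum u_i^2)$ over $[\ell_k,\ell_k+1]^k$. The argument of $p$ is within $O(\sqrt n)$ of the mean, so $p\gtrsim1/n$ there by the local limit theorem \cite[Section 5]{cha}. For the second claim, integrate over the circle of the remaining three coordinates.
\end{proof}

In particular $\mu(K_2)\ge e^{-C\sqrt n}$, and for events $B$ involving $n-3$ coordinates,
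\begin{equation}\label{iid}
\mu(B)\le e^{C\sqrt n}\,\pp(Y\in B).
\end{equation}

Next consider a triple with sum $m$ and ordered values $u_1\ge u_2\ge u_3$. Its circle has coordinates $m/3+r\cos(\theta+2\pi k/3)$, $k=0,1,2$. The whole circle is positive exactly when $\sqrt{u_1}<\sqrt{u_2}+\sqrt{u_3}$. In that case $u_1<4u_2$, $r<m/3$, and any two coordinates have sum at least $m/3$.

Otherwise we call the circle \emph{split}. The largest coordinate then keeps its position along each arc. Up to a permutation, the arc has endpoints $(m-s,s,0)$ and $(m-s,0,s)$, with $s\le m/2$. Since $u_1u_2+u_1u_3+u_2u_3=s(m-s)$, we have
\begin{equation}\label{split}
s/2\le u_2+u_3\le s .
\end{equation}
Also $r\asymp m$ and $s=\sqrt3\,r\sin\theta_0$, where $\theta_0\le\pi/3$ is half the angle of the arc. From now on a whole circle also counts as an arc. In both cases,
\begin{equation}\label{angle}
\text{angle of the arc}\asymp u_2/u_1 .
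\end{equation}

We measure the non-degeneracy of two positive numbers by
\[
\rho(u,v):=\min\Bigl\{1,\,u,\,v,\,\frac{|u-v|}{\sqrt{1+u+v}}\Bigr\}.
\]
\emph{Pair $a$} consists of the sites $a$ and $a+1$. It is \emph{$t$-good} if $\rho(x_a,x_{a+1})\ge t$, and simply \emph{good} if $\rho\gtrsim\delta$.

The \emph{six forms} of a triple are its three coordinates and their three absolute differences. Call the outcome of an update \emph{generic} if the largest coordinate keeps its position and each form is at least $c_0$ times its maximum over the arc. Here $c_0$ is a small absolute constant.

\begin{lmm}\label{one}
\begin{enumerate}
\item[$(a)$] An update is generic with probability at least $1/4$. After a generic update, each form is $\gtrsim$ the oscillation of any coordinate over the arc, and $\rho$ of any two coordinates is $\gtrsim$ $\rho$ of any two coordinates before the update.
\item[$(b)$] For any pair and any update, the probability that $\rho$ of the pair falls below $t$ times its previous value is $O(\sqrt t)$.
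\end{enumerate}
\end{lmm}
\begin{proof}
The modulus of a trigonometric polynomial of degree one is below $t$ times its maximum over an interval on a fraction $O(\sqrt t)$ of that interval (the Tur\'an--Nazarov inequality \cite{naz}). The largest coordinate keeps its position with probability at least $1/3$. This proves the first claim.

The maximum of each form is $\gtrsim r$ on a whole circle and at least $s$ on a split one, which proves the second. For the third, each coordinate has maximum at least $u_2$. On a whole circle all differences have the same maximum and all sums of two coordinates are comparable. On a split circle the maximum of each difference is $\gtrsim$ the corresponding sum $w$, and $w/\sqrt{1+w}\gtrsim\min\{1,u_2\}$.

For $(b)$, apply the same inequality to $u$, $v$ and $u-v$. If both sites are updated, $u+v$ changes by a bounded factor. If only $u$ is updated and $u+v$ grows by a factor above $4$, the new difference is at least half the new sum.
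\end{proof}

The \emph{charge} of a set of sites is the vector $(\sum x_i,\sum x_i^2)$ over that set.

\begin{lmm}\label{shift}
Let $\rho=\rho(u,v)$ and $\xi\in\rr^2$, with $|\xi|\le c\rho^2$. The charge of $(u,v)$ can be changed by $\xi$ in exactly one way that keeps the order. This multiplies $u$, $v$ and $u-v$ by $1+O(|\xi|/\rho^2)$, and changes each entry $w$ by $O(|\xi|\sqrt{1+w}/\rho)$.
\end{lmm}
\begin{proof}
If the charge is $(m,E)$, then $(u-v)^2=2E-m^2$ and $2uv=m^2-E$. Both are $\gtrsim\rho^2(1+m)$, and both change by $O(|\xi|(1+m))$. For the last claim, use $du=(2v\,dm-dE)/(2(v-u))$, and note that $(1+v)/|v-u|\lesssim\sqrt{1+u}/\rho$, whether or not $v\le2u$.
\end{proof}

\section{From local moves to long range moves}
This section bounds the effect of moving a small charge around the ring. The estimates hold whatever the heights of the sites along the way.

A \emph{sweep} of an interval of sites updates each of its triples once, from left to right. For a function $g$ on $K$, let $\Gamma_a(x)$ be the sum, over the intervals of length at most $100R$ that start at $a$, of $\ee(g(X')-g(x))^2$, where $X'$ is the result of sweeping $x$. Since updates preserve $\mu$,
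\begin{equation}\label{gamma}
\sum_a\int\Gamma_a\,d\mu\lesssim\cE(g).
\end{equation}

Let $x,x'\in K$ agree outside an interval $\Lambda$. Say that $x'$ is \emph{close to $x$ on $\Lambda$} if the following hold.
\begin{itemize}
\item The first pair of $\Lambda$ is good for $x$ and has the same order in $x'$.
\item On every initial segment of $\Lambda$ with at least two sites, the charges of $x$ and $x'$ differ by $O(\eta)$. The segment that omits only the last site is exempt if the last pair is disjoint from the first, is good for $x$, and has the same order in $x'$.
\end{itemize}

\begin{lmm}\label{sweep}
If $\Lambda$ starts at $a$, $|\Lambda|\le100R$, and $x'$ is close to $x$ on $\Lambda$, then $(g(x)-g(x'))^2\lesssim\Gamma_a(x)+\Gamma_a(x')$.
\end{lmm}
\begin{proof}
It suffices to show that the laws of the two swept configurations have a common part of mass $\gtrsim1$. Each step of a sweep acts on a pair, the \emph{carrier}, and one fresh site. It leaves behind an output $y$ and a new carrier $(p,p')$. With probability $\gtrsim1$, all steps from $x$ are generic, and then all carriers are good by Lemma \ref{one}. Fix such a history. We build a history from $x'$ with the same outputs and the same orders within carriers. The carriers must then differ in charge by the difference on the corresponding initial segment. In particular, the final configurations coincide.

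We claim that these carriers exist, that their entries and differences are within a factor $1+o(1)$ of those for $x$, and that their entries differ from those for $x$ by $o(\delta\sqrt{1+p+p'})$. Since $\eta=o(\delta^2)$, this follows from Lemma \ref{shift}, except at the exempt segment. There the fresh site has values $w$ and $w+\Delta$, where $\Delta=o(\delta\sqrt{1+w})$ by Lemma \ref{shift} applied to the last pair. Adding $(\Delta,2w\Delta+\Delta^2)$ to the charge of $(p,p')$ changes $(p-p')^2$ and $pp'$ by
\[
2\Delta(2w-p-p')+\Delta^2\qquad\text{and}\qquad\Delta(p+p'-w),
\]
respectively. Now $w$ and $p'$ are values of the same coordinate on one arc. By genericity, $w\lesssim p'$ and $|w-p'|\lesssim\min\{p,|p-p'|\}$. Also $\Delta=o(\min\{p',|p-p'|\})$. So both relative changes are $o(1)$, and the entries move by $O(|\Delta|)$. The remaining $O(\eta)$ of charge is covered by Lemma \ref{shift}. This proves the claim.

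Each step of the new history stays on one arc. Indeed, a triple on a split circle satisfies $u_1-u_2\ge\sqrt{u_1u_3}$. If it contains a good pair, then either that pair is $\{u_1,u_2\}$ or $u_3\gtrsim\delta$. In both cases $u_1-u_2\gtrsim\delta\sqrt{1+u_1}$. So before and after such a step the largest coordinate has the same position as in the history from $x$, where it did not move.

Finally, the output and the order have conditional density $\sqrt3/(\theta|p-p'|)$, where $\theta$ is the angle of the arc. By \eqref{angle} and the claim, these densities are comparable for the two histories.
\end{proof}

Let $T:\Omega\to K$ be a map on a subset of $K$, and let $S$ be a set of at most four sites. Suppose that for each $x\in\Omega$, $Tx$ is close to $x$ on $\Lambda$, and any $40R$ consecutive sites of $\Lambda$ contain a good pair disjoint from $S$. For such a pair $a$, away from the first and last pairs, define the \emph{hybrid} $T_ax\in K$. It equals $Tx$ on the part of $\Lambda$ before pair $a$ and equals $x$ after it, and pair $a$ makes up the charge as in Lemma \ref{shift}. We also count $x$ and $Tx$ as hybrids. Call $T$ a \emph{move on $\Lambda$} if, in addition, $T$ and each $T_a$ send $\mu$ on their domains to a measure $\lesssim\mu$.

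The factor $1/|x_a-x_{a+1}|$ in $\sigma$ barely changes under $T_a$. So for the last condition it suffices that $T_a$, as a map of the other $n-2$ coordinates, is injective with Jacobian $\gtrsim1$. For example, this holds when $T$ rotates the three coordinates in $S$ about $(1,1,1)$ by a fixed small angle.

\begin{prop}\label{move}
Let $T$ be a move on $\Lambda$. Suppose that $w,w^*\ge0$ and $w(x)\le w^*(z)$ for every hybrid $z$ of every $x\in\Omega$. Then
\[
\int_\Omega w\,(g\circ T-g)^2\,d\mu\lesssim|\Lambda|\sum_{a\in\Lambda}\int w^*\,\Gamma_a\,d\mu .
\]
\end{prop}
\begin{proof}
Pass from $x$ to $Tx$ through hybrids at disjoint good pairs, chosen so that consecutive ones differ on an interval of length at most $100R$. They are close on that interval, because the differences of charge on its initial segments are those between $x$ and $Tx$. Apply Lemma \ref{sweep} and the Cauchy--Schwarz inequality, and change variables in each term.
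\end{proof}

\section{From small Dirichlet form to regularity}
Call $g\ge0$ \emph{admissible at level $q$} if
\[
\int g^2\,d\mu=1,\qquad g^2\le n^{10}e^q,\qquad\mu(g>0)\le e^{1-q}.
\]
In this section and the next two, $g=g_n$ is admissible at a level $0\le q\le An+1$, and $I=I_n$ satisfies
\[
\cE(g)\le I,\qquad n^{-3}\le I\le n^{-11/7}.
\]
Put $\nu:=g^2\mu$ and $J:=n^{5/2}I$. `With high probability' refers to $\nu$ unless another measure is named.

\begin{lmm}\label{escape}
Let $P$ be a composition of $O(1)$ updates, and let $P^*$ be the composition in reverse order. If $P(x,B')\gtrsim1$ for $x\in B$ and $P^*(y,B)\le t$ for $y\in B'$, then $\nu(B)\lesssim t\,\nu(B')+\sum\cE_i(g)$, summed over the updates in $P$.
\end{lmm}
\begin{proof}
Integrate $g(x)^2\le2g(y)^2+2(g(x)-g(y))^2$ over $B\times B'$ against $\mu(dx)P(x,dy)=\mu(dy)P^*(y,dx)$.
\end{proof}

Call a pair \emph{bad} if it is not $\delta$-good. Say that $x$ has an \emph{edge} if, for some $a$, pair $a$ is $H^{-3}$-good and at least $R/3$ of the pairs $a+2l$, $1\le l\le2R$, are bad.

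\begin{lmm}\label{edge}
The $\nu$-probability of an edge is $\lesssim I$.
\end{lmm}
\begin{proof}
Fix $a$ and a set $L$ of at least $R/3$ values of $l$. Let $B_k$ be the event that pair $a+2k$ is $c^kH^{-3}$-good and that the pairs $a+2l$ with $l\in L$, $l>k$, are bad. By Lemma \ref{one}$(a)$, updates at $a+2k$ and $a+2k+1$ take $B_k$ into $B_{k+1}$ with probability at least $1/16$. If $k+1\in L$, the reversed updates take $B_{k+1}$ into $B_k$ with probability $\lesssim H^{-1/4}$, by Lemma \ref{one}$(b)$. Iterating Lemma \ref{escape} gives
\[
\nu(B_0)\lesssim H^{-R/12}+\sum_{i=a}^{a+4R}\cE_i(g).
\]
Since $H^{-R/12}\le n^{-4}$, summing over $a$ and $L$ completes the proof.
\end{proof}

A \emph{run} is a block of $R$ consecutive bad pairs. Call $x$ \emph{regular} if it has no run.

\begin{prop}\label{regular}
With high probability $x$ is regular and every pair is $n^{-C}$-good.
\end{prop}
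\begin{proof}
We have $\pp(\rho(Y_1,Y_2)<1/H)\lesssim1/H$ and $\nu\le e^{Cn}\mu$. By \eqref{iid} and a binomial bound, with high probability all but $n/\sqrt{\log n}$ pairs are $H^{-1}$-good. So we can number the sites in such a way that pairs $0$ and $1$ are $H^{-1}$-good with high probability. Suppose that they are, and that the first run starts at pair $j$. If $j\le R+3$, then $x$ has an edge. Otherwise let $a$ be the last $\delta$-good pair with $a\le j-2$, so that $a\ge j-R-1\ge3$. Call this event $\Omega_{j,a}$.

We create an edge at $a$ by taking charge from pair $1$. Let $u<v$ be the entries of pair $a$. As $t$ goes from $0$ to $3H^{-3}$, change them as follows:
\begin{itemize}
\item if $v\le2$, to $(u+t,v+2t)$;
\item if $v>2$ and $u\le1$, to $(u+t,v)$;
\item otherwise, lower $u+v$ by $t$ at fixed $u^2+v^2$.
\end{itemize}
In each case the pair stays good and ends up $H^{-3}$-good, and its charge moves at speed $O(1)$. Pair $1$ compensates, and stays good by Lemma \ref{shift}. The Jacobian up to any time is $\gtrsim\delta$.

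Treat the three cases separately, and cut the path into $N=H^{O(1)}$ steps of duration at most $\eta$. Each step is a move on $[1,a+1]$, with $S$ the union of the two pairs. Indeed, its hybrids translate the charge of pair $1$ by an amount that depends only on pair $a$. Let $\Omega^*_{j,a}$ be the set of points that differ from a point of $\Omega_{j,a}$ in at most six sites, all outside the run at $j$. It contains all the hybrids. By Proposition \ref{move},
\[
\nu(\Omega_{j,a})\le H^{O(1)}\Bigl(\nu(\Omega^*_{j,a}\cap\{\text{edge}\})+n\sum_{a'}\int_{\Omega^*_{j,a}}\Gamma_{a'}\,d\mu\Bigr).
\]
A point of $\Omega^*_{j,a}$ has a run at $j$, and each earlier run contains one of the six sites. So each point lies in $O(1)$ of these sets. By Lemma \ref{edge} and \eqref{gamma}, $\sum\nu(\Omega_{j,a})\le H^{O(1)}nI\to0$.

For the second claim, take $1\le l\le R$. Let $B$ be the event that pair $a-l$ is $\delta$-good and pair $a$ is not $n^{-C}$-good. A sweep of $l$ steps makes pair $a$ good with probability $\gtrsim1$. If $C$ is large, the reversed sweep then returns to $B$ with probability at most $n^{-3}$, by Lemma \ref{one}$(b)$. Apply Lemma \ref{escape} and sum over $a$ and $l$.
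\end{proof}

\section{The heights of the breathers}
We first show that sites of bounded height cannot hold the excess energy.

\begin{lmm}\label{two}
For fixed $L$, with high probability $\frac1n\sum_i\min\{x_i,L\}^2\le2+o(1)$.
\end{lmm}
\begin{proof}
Pass to a subsequence along which the empirical measure $\pi_x$ converges in law to a random measure $\pi$, necessarily of mean at most $1$. By \eqref{iid} and Sanov's theorem, $\pi$ has finite entropy relative to $Exp(1)$, and so it has a density $p$.

Let $f\in C_c^\infty((0,\infty)^3)$, and let $U$ be a fixed small rotation about $(1,1,1)$, acting on three distinct sites. Consider the set where any $40R$ consecutive sites contain a $\delta$-good pair avoiding those three. It is invariant under $U$ and contains all regular points. Cut the rotation into $\lceil1/\eta\rceil$ moves on the whole ring, started at the first such pair. By Proposition \ref{move}, the integral of $(g\circ U^{-1}-g)^2$ over the part of this set where $f\ne0$ is at most $H^{O(1)}nI\to0$.

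Since $U$ preserves $\mu$ and barely changes $\pi_x$, averaging over the three sites gives $\ee[\Psi(\pi)\int(f\circ U-f)\,d\pi^{\otimes3}]=0$ for every bounded Lipschitz $\Psi$. Thus, almost surely, for all $f$,
\[
\int\bigl((v-z)\partial_u+(z-u)\partial_v+(u-v)\partial_z\bigr)f\,d\pi^{\otimes3}=0 .
\]
Take $f=f_1(u)f_2(v,z)$ with $\int(v-z)f_2\,d\pi^{\otimes2}=1$. This gives $p'=(c_1+c_2u)p$ in the sense of distributions, and integrability forces $c_2\le0$. So $p$ is log-concave on $(0,\infty)$, and its second moment is at most twice the square of its mean.
\end{proof}

The next lemma is the source of the exponent $5/2$. Two tall sites release mass when their heights are pulled apart, and the energy that must be moved to release one unit is of order at most $V^{-1/2}$, where
\[
V(u,v):=(1/u-1/v)^2+\min\{u,v\}^{-3}.
\]
Let $2\le h\le H$. Say that $z$ is \emph{near} $x$ if they differ in at most five sites, and $|\sqrt{z_s}-\sqrt{x_s}|\le C_1\sqrt h$ for all $s$. Here $C_1$, and then $C_0$ below, are large absolute constants.

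\begin{lmm}\label{rotate}
Let $i,j,l$ be distinct sites. Let $\Lambda$ be the whole ring, or an interval containing them and the $2R$ sites before the first of them. Let $\Omega$ be a set of regular points with $x_i,x_j\ge C_0h$ and $x_l\le h$. Suppose that non-negative weights satisfy $w(x)\le w^*(z)$ and $w(x)/V(x_i,x_j)\le w^{**}(z)$ whenever $x\in\Omega$ and $z$ is near $x$. Then, uniformly in $h$,
\[
\int_\Omega w\,d\nu\lesssim\int_{\{h\le x_l\le Ch\}}w^*\,d\nu+H^{O(1)}|\Lambda|\sum_{a\in\Lambda}\int w^{**}\,\Gamma_a\,d\mu .
\]
\end{lmm}
\begin{proof}
Let $u_0\ge v_0$ be the values at $i,j$, and let $z_0=x_l$. Rotate them by
\[
\dot u=v-z,\qquad\dot v=z-u,\qquad\dot z=u-v .
\]
While $z\le v_0/4$ and $v\ge v_0/2$, the difference $u-v$ increases at speed $\asymp u_0$, so $z-z_0\asymp t(u-v)$. As long as $z-z_0\lesssim h$, we therefore have
\[
t\lesssim\min\bigl\{h/(u_0-v_0),\,\sqrt{h/u_0}\bigr\},\qquad\text{and hence}\qquad u_0t\lesssim\sqrt{hv_0}.
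\]
(For the second bound, consider $u_0\ge2v_0$ and $u_0<2v_0$ separately.) So the two provisos hold if $C_0$ is large, and the path stays near $x$.

Stop at the smallest $t\in2^{\mathbb Z}$ with $z-z_0\ge h$, and call the result $\Theta x$. Then $h\le z\le Ch$, and $t$ takes $O(\log n)$ values. Also $t\asymp h/(u-v)$ at the endpoint, so each point has $O(1)$ preimages under $\Theta$. Since rotations preserve $\mu$, the integral of $w\,(g\circ\Theta)^2$ is bounded by the first term.

The charges of the three sites move at speed $\lesssim u_0v_0$, and the bounds above give $u_0v_0t\lesssim hV^{-1/2}$. So the rotation is a composition of $N\asymp hV^{-1/2}/\eta$ equal moves, with $N$ a power of $2$. Their hybrids are near $x$ by Lemma \ref{shift}. Split $\Omega$ into $O(\log^2n)$ pieces according to $t$, $N$, the direction of rotation and the starting good pair. On each piece, the Cauchy--Schwarz inequality and Proposition \ref{move} bound the integral of $w\,(g\circ\Theta-g)^2$ by the second term.
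\end{proof}

From now on a \emph{breather} is a site with $x_i>H^2$. Let $k$ be the number of breathers, $F$ their total mass and $G$ their total energy.

\begin{prop}\label{heights}
With high probability, no coordinate lies in $[H/2,H^2]$, and
\[
G\ge\frac{(b-2)n}2,\qquad k\le\max\{1,H^{O(1)}J^{2/7}\},\qquad0\le\sqrt{kG}-F\le\frac{H^{O(1)}J}{\sqrt k}.
\]
\end{prop}
\begin{proof}
We use Lemma \ref{rotate} three times. In the first two, $h$ is a large constant, $\Lambda$ is the ring, and we sum over $i,j,l$. Note that at least $n/2$ sites have $x_l\le2$, and at most $n/h$ have $x_l\ge h$. In both uses, $w^*$ is a constant times the formula for $w$, and $w^{**}=H^{O(1)}w^*$. The summed right hand side is then $\lesssim1/h+o(1)$.

First take $w=x_i^2x_j^2/n^3$ on the set where $x_i,x_j\in[C_0h,H^2]$. This shows that the energy per site held at these heights has second moment $\lesssim1/h+o(1)$. Since $h$ is arbitrary, Lemma \ref{two} gives the bound on $G$.

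Next let $\psi(u):=\exp(-\mathrm{dist}(\sqrt u,[\sqrt{H/2},H])/\sqrt h)$, and take
\[
w=\frac{\psi(x_i)}{1+\sum_s\psi(x_s)}\cdot\frac{x_j^2}{n^2}
\]
on the set where $x_i\in[H/4,4H^2]$ and $x_j>H^2$. Sites outside $[H/4,4H^2]$ contribute $o(1)$ to $\sum\psi(x_s)$. So if $G\gtrsim n$ and some coordinate lies in $[H/2,H^2]$, the weights have sum $\gtrsim1$. This event therefore has probability $o(1)$.

Finally take $h=H$, and consider regular $x$ with no coordinate in $[H/2,H^2]$. Let $i$ be a breather such that $l=i-1$ is not one, and let $j\ne i$ be the next breather, $d$ sites further on. Choose $|\Lambda|\lesssim d$, put $\hat I:=H^{C_2}I$, and take
\[
w=\min\{1,V(x_i,x_j)/(d\hat I)\},\qquad w^*=1_{B_{ij}},\qquad w^{**}=1_{B_{ij}}/(d\hat I).
\]
Here $B_{ij}$ is the event that $i$ and $j$ are consecutive among the sites of height above $H^{3/2}$, and that at most five coordinates lie in $[H/2,H^{3/2}]$. Sum over $i$ and $j$. The first term is $o(1)$ by the previous paragraph. For a given point, each $a$ lies in $O(1)$ of the intervals whose $B_{ij}$ occurs, so the second term is at most $H^{O(1)}I/\hat I$. If $C_2$ is a large absolute constant, we get with high probability
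\begin{equation}\label{slope}
\sum V(x_i,x_j)/d\le\hat I .
\end{equation}

Since $V\ge(bn)^{-3/2}>\hat I$, no two breathers are adjacent. So if $k\ge2$, the sum runs over all consecutive breathers, and $\sum d=n$. By the Cauchy--Schwarz inequality,
\[
\sum_{\text{breathers}}x_i^{-3/2}\le(n\hat I)^{1/2},\qquad(1/x_i-1/x_j)^2\le n\hat I\ \text{ for all breathers }i,j.
\]
H\"older's inequality now gives $k\le(n\hat I)^{2/7}G^{3/7}\lesssim(n^{5/2}\hat I)^{2/7}$. Also
\[
0\le kG-F^2=\tfrac12\sum_{i,j}(x_i-x_j)^2\le n\hat IG^2,
\]
where the sum is over breathers. Dividing by $\sqrt{kG}$ completes the proof.
\end{proof}

\section{An entropy estimate}
We now show that, apart from the breathers, the coordinates have nearly the largest possible entropy. This ties the level $q$ to the mass $F$. Put $q_*:=n-\log Z$.

\begin{prop}\label{main}
Fix $\ep>0$ and let $n$ be large. Suppose that $g$ is admissible at a level $0\le q\le An+1$, and that $\cE(g)\le Jn^{-5/2}$ with $n^{-1/2}\le J\le n^{13/14}$. Then there is an integer $1\le k\le\max\{1,n^\ep J^{2/7}\}$ such that
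\[
\bigl|q+q_*-\sqrt{(b-2)nk}\bigr|\le n^\ep\bigl(1+J/\sqrt k\bigr).
\]
\end{prop}
\begin{proof}
It suffices to argue along an arbitrary sequence of such $g$, $q$ and $J$, with $\alpha$ small in terms of $\ep$.

\emph{Step 1: removing the constraints.} Let $k_0\le n^{1/3}$ be the bound on $k$ in Proposition \ref{heights}, and let $M_0:=c\sqrt{n/k_0}$. If $c$ is small, the sites of height above $2M_0$ hold energy $\gtrsim n$ with high probability.

Fix a site $j$ and write $M=x_j$. For $\lambda>0$, put $y_i:=x_i/\lambda$ for $i\ne j$. Given $y$, the two constraints are equations for $(\lambda,M)$ with Jacobian $2n(M-b)/\lambda$. They reduce to a quadratic equation, so at most one solution has $M>b$. On that set,
\[
\mu(dx)\,d\lambda=\omega(y)\,dy,\qquad\omega:=\frac{\lambda^n}{2nZ(M-b)},
\]
and differentiating the constraints gives
\begin{equation}\label{ode}
\frac{\partial\log\lambda}{\partial y_i}=-\frac{\lambda(M-x_i)}{n(M-b)},\qquad
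\frac{\partial M}{\partial y_i}=\lambda\,\frac{b-x_i-M(M-x_i)/n}{M-b}.
\end{equation}
Define
\begin{align*}
\chi&:=n^{-1/4}(M-M_0)_+(1-\sqrt n|\lambda-1|)_+,\\
\bar\chi&:=n^{-1/4}M\,1\{M\ge M_0/2,\ |\lambda-1|\le2/\sqrt n\}.
\end{align*}
Let $\Omega_j$ be the set of $y$ such that at most $k_0$ coordinates exceed $H$, and any $3R$ consecutive pairs include a $(\delta/2)$-good pair not containing $j$. Put $u_j:=g\chi\sqrt\omega$, extended by zero, and $v_j:=u_j1_{\Omega_j}$. Then $\sum_j\|u_j\|^2\lesssim1$, and $\sum_j\|v_j\|^2\gtrsim1$ by Propositions \ref{regular} and \ref{heights}.

Let $\pp$ be the law of $(j,y)$ with density proportional to $v_j(y)^2$. Under $\pp$, the law of $(x,\lambda)$ is at most a constant times the product of $\nu$ and the uniform law on $|\lambda-1|\le n^{-1/2}$. So events of high $\nu$-probability have high $\pp$-probability.

\emph{Step 2: each coordinate is nearly exponential.} Let $\phi$ be the density of $Exp(1)$ conditioned on $(0,H]$. Let $D_{ij}$ be the squared $L^2$ distance from $v_j$ to the functions $\sqrt{\phi(y_i)}\,f$, with $f$ independent of $y_i$. Put $D_i:=\sum_{j\ne i}D_{ij}$. We claim that
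\begin{equation}\label{dbound}
\sum_iD_i\le D:=H^{O(1)}(n^2I+k_0).
\end{equation}
Let a tilde denote division by $\sqrt{\phi(y_i)}$, and let $y'$ be $y$ with $y_i$ replaced by $y_i'$. Then
\[
D_{ij}=\int_{\{y_i>H\}}v_j^2\,dy+\iint_{\{y_i'<y_i\le H\}}(\tilde v_j(y)-\tilde v_j(y'))^2\phi(y_i)\phi(y_i')\,dy_i'\,dy .
\]
The first terms sum to $O(k_0)$. In the second we may assume that $y$ or $y'$ is in $\Omega_j$. If only one is, replacing $v_j$ by $u_j$ costs a factor $2$, plus $2\tilde u_j^2$ evaluated at the point outside $\Omega_j$. That point has a block of $3R$ pairs violating the definition, and $i$ must lie in the first such block. So these errors sum to $O(1)$.

Suppose that the segment $0<y_i\le H$ meets $\{\chi>0\}$. By \eqref{ode}, along this segment $M$ changes by $O(H^2/M_0)$ and $\lambda$ by $O(H/n)$, and $\partial\log\omega/\partial y_i=-1+O(H/M_0)$. Writing $x'$ for the point of $K$ given by $y'$, we get
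\[
(\tilde u_j(y)-\tilde u_j(y'))^2\phi(y_i)\lesssim\bar\chi^2\omega(y)\bigl((g(x)-g(x'))^2+H^4M_0^{-2}g(x)^2\bigr).
\]
The last term contributes $O(nH^4/M_0^2)=O(H^4k_0)$ in total.

For the other term, fix $y_i-y_i'$ and lower $y_i$ in $H^{O(1)}$ equal steps of size at most $\eta/H$. At the intermediate points, $\bar\chi^2\omega$ is $\gtrsim$ its initial value. For fixed $\lambda$, each step is a move on the ring, with $S=\{i,j\}$, started at the first good pair avoiding $S$. Indeed, by \eqref{ode} it changes $(x_i,x_j)$ by a function of $(x_i,x_j)$ with Lipschitz constant $o(1)$, and multiplies all other coordinates by a factor $1+O(\eta/n)$ that depends only on $(x_i,x_j)$. So the hybrids are injective with Jacobian $\asymp1$, and the changes in the charges of the sites have absolute sum $O(\eta)$. Apply Proposition \ref{move} with weights proportional to $x_j^2$. Summing over $j$ and integrating over $\lambda$ gives $H^{O(1)}nI$ for each $i$. This proves \eqref{dbound}.

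\emph{Step 3: the joint density.} Since $D=o(n)$, we can renumber the ring so that $D_{n-1}+D_n=o(1)$. Let $\phi_0:=\phi+n^{-3}1_{(H,n]}$. For $i\ne j$, let $p_i$ be the conditional density of $y_i$ under $\pp$, given $j$ and the earlier coordinates, and put
\[
r_i:=\log\frac{p_i(y_i)}{\phi_0(y_i)},\qquad h_i^2:=\int(\sqrt{p_i}-\sqrt{\phi_0})^2 .
\]
Set $r_j=h_j=0$. Hellinger distance decreases under marginalization, so $\ee h_i^2\lesssim D_i+n^{-2}$.

With high $\pp$-probability, $r_i\le2H$ for all $i$. For $i\ge n-1$ this follows from $\ee h_i^2\to0$. Let $i\le n-2$. If $r_i>2H$, then $p_i(y_i)\ge e^H$. Taking a union over $j$, this puts $x_i$ in a set of Lebesgue measure at most $2ne^{-H}$, determined by $\lambda$ and $x_1,\ldots,x_{i-1}$. An arc that contains an $n^{-C}$-good pair has radius and angle $\gtrsim n^{-C-1}$. So the update at $i$ has probability at most $n^{-3}$ of landing in that set with pair $i$ being $n^{-C}$-good. By Lemma \ref{escape} with $B'=K$, for each $\lambda$ this event has $\nu$-probability $\lesssim n^{-3}+\cE_i(g)$. Now sum over $i$ and use Proposition \ref{regular}.

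Let $\zeta_i:=1-e^{-r_i/2}$. Given the past, $\zeta_i$ has mean at most $h_i^2/2$ and second moment at most $h_i^2$. Hence $\ee(\sum\zeta_i)_++\ee\sum\zeta_i^2\lesssim D$. When $r_i\le2H$ we have $r_i\le2\zeta_i+8H\zeta_i^2$. So $r:=\sum r_i$ satisfies
\begin{equation}\label{rbound}
-\log n\le r\le H^2D
\end{equation}
with high $\pp$-probability. The lower bound holds because $\ee e^{-r}\le2$.

\emph{Step 4: conclusion.} With high $\pp$-probability, $\log g^2=q+O(\log n)$ by admissibility, and both $\log\chi$ and the logarithm of the probability of $j$ are $O(\log n)$. Moreover $y_i>H$ exactly when $i$ is a breather. Therefore
\begin{align*}
r&=q-\log Z+n\log\lambda+(n-F)/\lambda+O(k\log n)\\
&=q+q_*-F+O(k\log n),
\end{align*}
where we used $|\lambda-1|\le n^{-1/2}$ and $F\le\sqrt{bnk}$. By \eqref{rbound}, $|q+q_*-F|\lesssim H^2D$.

By Hoeffding's inequality, the event
\[
\Bigl|\sum_iy_i^21\{y_i\le H\}-2n\Bigr|>CH^3\sqrt{nD}
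\]
has measure at most $4e^{-2H^2D}$ under the product of the $\phi_0$. By \eqref{rbound}, its $\pp$-probability tends to zero. Thus $G=(b-2)n+O(H^3\sqrt{nD})$, and since $k\le D$, we get $\sqrt{kG}=\sqrt{(b-2)nk}+O(H^3D)$.

Take a point at which all these estimates and those of Proposition \ref{heights} hold. There,
\[
\bigl|q+q_*-\sqrt{(b-2)nk}\bigr|\le H^{O(1)}\bigl(J/\sqrt n+k_0+J/\sqrt k\bigr).
\]
Finally, $k\le k_0=\max\{1,H^{O(1)}J^{2/7}\}$ gives $k_0\le H^{O(1)}(1+J/\sqrt k)$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}
Theorem \ref{thm1} is the case $Q=An$ of Theorem \ref{thm3}. For an integer $q$, let $\gamma_q$ be the infimum of $\cE(g)$ over the functions admissible at level $q$.

\begin{lmm}\label{level}
Let $0\le f\le e^q$ with $\int f\,d\mu\le1$, and let $f_t$ be its evolution under the dynamics. For $t\ge5\gamma_q^{-1}\log n$,
\[
\int(f_t-e^{q-1})_+\,d\mu\le2n^{-5}.
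\]
\end{lmm}
\begin{proof}
Let $u:=(f_t-e^{q-1})_+$. Then $u\le e^q$, $\mu(u>0)\le e^{1-q}$ and $\|u\|^2\le e^q$. Since $u$ is an increasing $1$-Lipschitz function of $f_t$, we have $\frac d{dt}\|u\|^2\le-2\cE(u)$. As long as $\|u\|^2\ge n^{-10}e^q$, the function $u/\|u\|$ is admissible, so $\|u\|^2$ decays at rate at least $2\gamma_q$. Hence $\|u\|^2\le n^{-10}e^q$ at the stated time, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\ep$ be small. When $J=n^{-4\ep}$, Proposition \ref{main} forces $k=1$. Applied to $g=1$ and $q=0$, it gives $|q_*-\sqrt{(b-2)n}|\le2n^\ep$. Applied to general $g$, it then gives
\begin{equation}\label{floor}
\gamma_q\ge n^{-5/2-4\ep}\qquad\text{for }4n^\ep<q\le\lceil Q\rceil .
\end{equation}

Let $N(J)$ be the number of integers $0\le q\le\lceil Q\rceil$ with $\gamma_q<Jn^{-5/2}$, and put $W:=\min\{n^{1/14},Q/\sqrt n\}$. We claim that
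\begin{equation}\label{count}
N(J)\lesssim n^{3\ep}(1+J)W\qquad\text{for }n^{-1/2}\le J\le n^{13/14}.
\end{equation}
If $J\le\sqrt n$, the integer in Proposition \ref{main} satisfies both $k\le n^{\ep+1/7}$ and $\sqrt{nk}\lesssim n^\ep Q$. So the largest possible value $k_1$ has $\sqrt{k_1}\lesssim n^\ep W$, and also $k_1\le n^\ep(1+J)$. Then
\[
N(J)\lesssim n^\ep\sum_{k\le k_1}(1+J/\sqrt k)\lesssim n^{3\ep}(1+J)W.
\]
If $J\ge\sqrt n$, the proposition gives $q\lesssim n^\ep(\sqrt nJ^{1/7}+J)\lesssim n^{\ep+1/14}J$, and trivially $N(J)\lesssim Q\le JQ/\sqrt n$. This proves \eqref{count}.

Summing over dyadic $J$ and using \eqref{floor}, we get
\[
\sum_{4n^\ep<q\le\lceil Q\rceil}\gamma_q^{-1}\lesssim n^{5/2+8\ep}W+Qn^{11/7}\lesssim n^{2+8\ep}\min\{Q,n^{4/7}\}.
\]
Apply Lemma \ref{level} to these levels in decreasing order, each time discarding the part of the density above $e^{q-1}$. The discarded mass is $O(n^{-4})$, and upper bounds on densities are preserved by the dynamics. So for $t\ge n^{2+9\ep}\min\{Q,n^{4/7}\}$ and every $B\subset K$,
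\[
\pp(X(t)\in B)\le e^{4n^\ep}\mu(B)+O(n^{-4}).
\]

It is shown in \cite[Section 7]{cha} that, with $\kappa=199/400$,
\[
\mu\bigl(|M_1-\sqrt{(b-2)n}|>Cn^\kappa\ \text{ or }\ M_2>Cn^\kappa\bigr)\le Ce^{-n^\kappa/C}.
\]
By \eqref{iid} and Hoeffding's inequality, a fixed deviation of the empirical measure from $Exp(1)$ has $\mu$-probability at most $e^{-cn}$. Hence $X(t)$ is localized. Since $\ep$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
Part $(b)$ follows from Theorem \ref{thm3}, because $\mu(K_2)\ge e^{-C\sqrt n}$.

\begin{proof}[Proof of part $(a)$]
Assume that $\ep$ is small, and put $\beta:=\ep/10$ and $c_l:=\cos(2\pi l/n)$. Let $u,v$ be the two distinguished coordinates, and let a prime indicate that they are omitted. Define
\begin{align*}
A_1&:=n^{-2\beta}{\max}'x_l, & A_2&:=n^{-1/2-\beta}\bigl|{\textstyle\sum'}(x_l^2-2)\bigr|,\\
A_3&:=n^{-1/2-\beta}\bigl|{\textstyle\sum'}c_l(x_l^2-2)\bigr|, & A_4&:=n^{-1/4}\max\{|u-\ell|,|v-\ell|\}.
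\end{align*}
Let $U$ be the set where all four are at most $1$, and $U_0$ the set where all four are at most $1/5$. Let $B:=\{\max\{A_1,A_2,A_3\}>1/5\}$.

On $U$ we have $u^2+v^2=2\ell^2+O(n^{1/2+\beta})$, and therefore
\begin{equation}\label{sum}
u+v=2\ell+O(n^\beta).
\end{equation}
This also holds on $K_2$. Apply Lemma \ref{vol}, eliminating $u$, $v$ and one more site (for $A_1$, use two choices of that site). With Bernstein's inequality for the variables $\min\{Y_l^2,n^{4\beta}\}$, it gives
\begin{equation}\label{static}
\sigma(U)\le e^{Cn^\beta}\sigma(K_2),\qquad\sigma((U\cup K_2)\cap B)\le e^{-cn^{2\beta}}\sigma(K_2).
\end{equation}
In particular $X(0)\in U_0$ with probability tending to one.

By \eqref{split}, one update cannot take a point of $U_0$ out of $U$. So up to and including its exit from $U_0$, $X(t)$ agrees with the process in which jumps out of $U$ are suppressed. That process is reversible for $\mu(\cdot\mid U)$. Run it in equilibrium until time $T:=n^{5/2-10\beta}$. It visits $B$ with probability at most $(1+nT)\sigma(U\cap B)/\sigma(U)$.

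Let $\Phi:=\sum_lc_lx_l^2$. An update conserves the energy of its triple, and within $U$ it changes each $x_l^2$ by $O(n^{4\beta})$. So it changes $\Phi$ by $O(n^{4\beta-1})$. By the decomposition of Lyons and Zheng \cite{lz}, $\Phi(X(t))-\Phi(X(0))$ is half the sum of a forward and a backward martingale increment. These martingales have jumps $O(n^{4\beta-1})$ and predictable quadratic variation $O(Tn^{8\beta-1})=O(n^{3/2-2\beta})$. The exponential martingale inequality gives
\[
\pp\Bigl(\sup_{t\le T}|\Phi(X(t))-\Phi(X(0))|\ge cn^{3/4}\Bigr)\le4e^{-c'n^{2\beta}}.
\]

Starting instead from $\mu(\cdot\mid K_2)$, restricted to $U$, multiplies both probabilities by at most $\sigma(U)/\sigma(K_2)$. By \eqref{static}, both still tend to zero. On $U$ we have $\Phi=u^2-v^2+O(n^{1/2+\beta})$, which is initially $O(n^{1/2+\beta})$. An exit from $U_0$ that avoids $B$ has $A_4>1/5$, and then $|\Phi|\gtrsim n^{3/4}$ by \eqref{sum}. So with probability tending to one, the process stays in $U_0$ until time $T$.
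\end{proof}

\end{document}
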